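\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{tikz}

\newcommand{\rr}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\one}{\mathbf 1}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The spectrum of the infinity Laplacian need not be discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Dirichlet spectrum of the infinity Laplacian, in the sense of Juutinen and Lindqvist, need not be discrete or even countable. On the unit cube of $\rr^n$, $n\ge2$, every number $\Lambda\ge20$ is an eigenvalue. On the unit square we find all eigenvalues up to $2+2\sqrt2$: they are the numbers $2+2j/\sqrt{j^2+1}$, $j\ge0$, and the whole interval $[4,2+2\sqrt2]$. As an application, the number of eigenvalues of the $p$-Laplacian on the square that lie below the fifth Ljusternik--Schnirelman eigenvalue tends to infinity with $p$. The proofs rest on comparison with cones and on rays along which an eigenfunction is affine.
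\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\rr^n$, $n\ge2$, be a bounded domain. For $1<p<\infty$, a number $\lambda$ is an eigenvalue of the $p$-Laplacian if
\begin{equation}\label{peq}
-\operatorname{div}\big(|Du|^{p-2}Du\big)=\lambda|u|^{p-2}u
\end{equation}
has a nonzero weak solution $u\in W^{1,p}_0(\Omega)$. We write $\sigma_p(\Omega)$ for the set of the corresponding numbers $\lambda^{1/p}$.

Juutinen--Lindqvist--Manfredi \cite{JLM} found the limit of \eqref{peq} as $p\to\infty$ for positive solutions, and Juutinen--Lindqvist \cite{JL} extended it to solutions that change sign. With $\Delta_\infty u=\langle D^2u\,Du,Du\rangle$, the limit equation is
\begin{equation}\label{eq}
\begin{cases}
\min\{|Du|-\Lambda u,\,-\Delta_\infty u\}=0&\text{where }u>0,\\
-\Delta_\infty u=0&\text{where }u=0,\\
\max\{-|Du|-\Lambda u,\,-\Delta_\infty u\}=0&\text{where }u<0.
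\end{cases}
\end{equation}
The \emph{spectrum} $\sigma_\infty(\Omega)$ is the set of $\Lambda>0$ for which \eqref{eq} has a nonzero viscosity solution $u\in C(\overline\Omega)$ with $u=0$ on $\partial\Omega$.

The bottom of the spectrum is well understood. The first eigenvalue is the reciprocal of the inradius \cite{JLM}, and the second is the reciprocal of the largest radius of two disjoint equal balls in $\Omega$ \cite{JL}. First eigenfunctions were studied further by Yu \cite{Y} and Hynd--Smart--Yu \cite{HSY}. Higher eigenvalues can be produced as limits of minimax values \cite{JL,CD}, and higher eigenfunctions have been computed by Bozorgnia--Bungert--Tenbrinck \cite{BBT}.

Much less is known about the spectrum as a set. Whether it is discrete is a long-standing question for $p\ne2$ and $n\ge2$; see Lindqvist \cite{L}. To our knowledge, the case $p=\infty$ has been open since \cite{JL}. We answer it in the negative, by relating \eqref{eq} to packings of balls of two colors.

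Put $d(x)=\dist(x,\partial\Omega)$. An \emph{$r$-configuration} is a pair of compact subsets $Z^+,Z^-$ of $\{x\in\Omega:d(x)\ge r\}$, not both empty, such that
$$|z-z'|\ge2r\quad\text{for all }z\in Z^+,\ z'\in Z^-.$$
Their points are called \emph{centers}. Thus the balls $B(z,r)$ lie in $\Omega$, and they may overlap only if they have the same sign. A unit vector $\nu$ is a \emph{contact direction} at $z\in Z^\pm$ if $z+r\nu\in\partial\Omega$ or $z+2r\nu\in Z^\mp$. The configuration is
\begin{itemize}
\item \emph{saturated} if $Z^+$ and $Z^-$ are nonempty and every $x\in\Omega$ with $d(x)>r$ is within distance $2r$ of each of them;
\item \emph{jammed} if, at every center, the convex hull of the contact directions contains $0$.
\end{itemize}

\begin{thm}\label{crit}
Let $\Omega\subset\rr^n$ be a bounded domain and $r>0$. Consider the statements

\noindent{\rm({\bf A})} $\Omega$ has a saturated $r$-configuration;

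\noindent{\rm({\bf B})} $1/r\in\sigma_\infty(\Omega)$;

\noindent{\rm({\bf C})} $\Omega$ has a jammed $r$-configuration.

\noindent Then {\rm({\bf A})} $\Rightarrow$ {\rm({\bf B})} $\Rightarrow$ {\rm({\bf C})}.
\end{thm}

On the square $Q=(0,1)^2$ the two criteria together determine the lower part of the spectrum. Set
$$\mu_j=2+\frac{2j}{\sqrt{j^2+1}},\qquad j=0,1,2,\dots,$$
so that $\mu_0=2$, $\mu_1=2+\sqrt2$ and $\mu_j\uparrow4$.

\begin{thm}\label{square}
$\sigma_\infty(Q)\cap(0,2+2\sqrt2\,]=\{\mu_j:j\ge0\}\cup[4,2+2\sqrt2\,]$.
\end{thm}

Intervals of eigenvalues occur in every dimension, and they require neither corners nor flat sides.

\begin{thm}\label{half}
\begin{enumerate}
\item[(i)] For $n\ge2$, we have $[20,\infty)\subset\sigma_\infty((0,1)^n)$. The same holds for every bounded domain whose boundary lies in the union of the hyperplanes $\{x_i=k\}$, $1\le i\le n$, $k\in\mathbb Z$.
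\item[(ii)] The spectrum of every rectangular box in $\rr^n$, $n\ge2$, contains a half-line.
\item[(iii)] The spectrum of the unit disc contains an interval of positive length.
\end{enumerate}
\end{thm}

The numbers $\mu_j$ also govern the $p$-Laplacian for large finite $p$.

\begin{thm}\label{finite}
Let $b\in(2,4)$ be different from every $\mu_j$. As $p\to\infty$, the set $\sigma_p(Q)\cap(0,b]$ converges to $\{\mu_j:\mu_j<b\}$ in the Hausdorff distance.
\end{thm}

Recall the Ljusternik--Schnirelman eigenvalues
$$\lambda_k(p)=\inf_A\max_{u\in A}\|Du\|_p^p,$$
where $A$ runs over the compact symmetric subsets of $\{u\in W_0^{1,p}:\|u\|_p=1\}$ of Krasnoselskii genus at least $k$. A second classical question is whether they exhaust the eigenvalues \cite{L}.

\begin{cor}\label{nonLS}
For every $N$ there is $p_N$ with the following property. If $p\ge p_N$, the $p$-Laplacian on $Q$ has $N$ eigenvalues smaller than $\lambda_5(p)$ that do not belong to $\{\lambda_k(p)\}_{k\ge1}$, and any two of them are separated by an interval free of eigenvalues.
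\end{cor}

\begin{rem}
a) Eigenvalues outside the minimax sequence were found by Binding--Rynne \cite{BR} for periodic problems in one dimension. Brasco--Franzina \cite{BF} found such eigenvalues, and accumulating ones, when the two sides of \eqref{peq} have different homogeneity. For \eqref{peq} itself, the closest result known to us is a preprint of Bobkov \cite{B}, which we quote from memory and do not use. It gives such an eigenvalue for $p$ near $2$ on rectangles near the square. Corollary \ref{nonLS} treats all large $p$ and gives an unbounded number of them below a fixed minimax level.

b) The sequences of Dr\'abek--Robinson \cite{DR} and Perera \cite{P} are termwise at least $\lambda_k(p)$. Hence the eigenvalues in Corollary \ref{nonLS} can be chosen outside these sequences too.

c) We do not decide whether $\sigma_p(\Omega)$ is discrete for a fixed finite $p$. We also leave open whether $\sigma_\infty(\Omega)$ contains a half-line for every $\Omega$.
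\end{rem}

\subsection{Outline of ideas of proofs}

The proof of ({\bf B}) $\Rightarrow$ ({\bf C}) adapts the geometric argument that Fa--Wang--Zhou \cite{FWZ} use for absolute minimizers, which develops that of Crandall--Evans \cite{CE}. Comparison with cones makes the Hamilton--Jacobi flows convex or concave in time. Where a global slope bound is attained, equality holds in this convexity, and the function is affine along a ray; see Claim A in the proof of \cite[Theorem 5.1]{FWZ}. There the rays are infinite, and they force a blow-up limit to be linear.

We apply this mechanism to the eigenfunction itself, normalized by $\|u\|_\infty=r=1/\Lambda$. The proofs have three main points.
\begin{enumerate}
\item[(a)] The function $u$ is $1$-Lipschitz, and comparison with cones of slope less than $1$ is available only while $|u|<r$. A ray of slope $1$ that leaves $\{u=r\}$ therefore continues until it meets $\partial\Omega$ or $\{u=-r\}$. Its length is exactly $r$ or $2r$, and this gives ({\bf C}).
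\item[(b)] Conversely, the cones over a saturated configuration give an ordered subsolution and supersolution that agree at the centers, so Perron's method produces a solution that changes sign. No balance of forces between different balls is required. A ring of four discs can then turn inside the square while its radius varies; see Figure \ref{fig}.
\item[(c)] For finite $p$, the heights of the $j+1$ cones over a zigzag configuration provide a $j$-dimensional local linking at the level $\mu_j$.
\end{enumerate}

Perron's method was applied to first eigenfunctions by Liu--Mitsuishi \cite{LM}. Balanced packings appear as critical points in the work of Baryshnikov--Bubenik--Kahle \cite{BBK}. The idea that homological critical values at an endpoint exponent yield non-minimax eigenvalues was used on graphs by Zhang \cite{Z}.

\begin{figure}[ht]
\begin{tikzpicture}[scale=3.6]
\draw (0,0) rectangle (1,1);
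\foreach \x in {0.2566,0.5811}{
 \draw (\x,0.2566) circle (0.2566); \node[below] at (\x,0.2566){$+$};}
\foreach \x in {0.4189,0.7434}{
 \draw[dashed] (\x,0.7434) circle (0.2566); \node[above] at (\x,0.7434){$-$};}
\draw[thick] (0.2566,0.2566)--(0.4189,0.7434)--(0.5811,0.2566)--(0.7434,0.7434);
\begin{scope}[xshift=1.3cm]
\draw (0,0) rectangle (1,1);
\draw (0.353,0.2222) circle (0.2222); \node[below] at (0.353,0.2222){$+$};
\draw (0.647,0.7778) circle (0.2222); \node[above] at (0.647,0.7778){$+$};
\draw[dashed] (0.7778,0.353) circle (0.2222); \node[right] at (0.7778,0.353){$-$};
\draw[dashed] (0.2222,0.647) circle (0.2222); \node[left] at (0.2222,0.647){$-$};
\draw[thick] (0.353,0.2222)--(0.7778,0.353)--(0.647,0.7778)--(0.2222,0.647)--cycle;
\end{scope}
\end{tikzpicture}
\caption{A zigzag with $\Lambda=\mu_3$ and a ring with $\Lambda=9/2$.}\label{fig}
\end{figure}

\section{Preliminaries}

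Throughout, $r=1/\Lambda$. A continuous function $u$ is a viscosity \emph{subsolution} of \eqref{eq} exactly when, for every $\phi\in C^2$ and every local maximum point $x\in\Omega$ of $u-\phi$,
\begin{align}
&|D\phi(x)|\ge-\Lambda u(x),\label{sa}\\
&\Delta_\infty\phi(x)\ge0\quad\text{if }|D\phi(x)|>\Lambda u(x).\label{sb}
\end{align}
It is a \emph{supersolution} when $-u$ is a subsolution. Equivalently, these are the sub- and supersolutions of $G(u,Du,D^2u)=0$, where
$$G(t,\xi,X)=\operatorname{median}\big\{-|\xi|-\Lambda t,\ |\xi|-\Lambda t,\ -\langle X\xi,\xi\rangle\big\}$$
is continuous, odd and degenerate elliptic; compare \cite{BBT}. In particular, maxima and uniform limits of subsolutions are subsolutions \cite{CIL}.

The lemmas of this section are variants of standard facts \cite{CEG,JLM,JL}. We include their short proofs.

\begin{lem}\label{cones}
Let $u\in C(\overline\Omega)$ be a subsolution, $V\subset\Omega$ open and $a\notin V$. If $k>0$ and $k\ge\Lambda\sup_Vu$, then $u-k|\cdot-a|$ attains its maximum over $\overline V$ on $\partial V$.
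\end{lem}

\begin{proof}
Suppose not, and let $\psi(t)=(k+\epsilon)t-\epsilon^2t^2$. For small $\epsilon>0$, the function $u-\psi(|\cdot-a|)$ has a maximum point in $V$. At that point $\phi=\psi(|\cdot-a|)$ satisfies $|D\phi|=\psi'>k\ge\Lambda u$ and $\Delta_\infty\phi=(\psi')^2\psi''<0$. This contradicts \eqref{sb}.
\end{proof}

\begin{lem}\label{lip}
Let $u\in C(\overline\Omega)$ vanish on $\partial\Omega$. Then $u$ is $1$-Lipschitz in each of the following cases:
\begin{enumerate}
\item[(i)] $u$ is a subsolution and $-d\le u\le r$;
\item[(ii)] $u$ is a solution and $|u|\le r$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (i), apply Lemma \ref{cones} with $a\in\overline\Omega$, $V=\Omega\setminus\{a\}$ and $k=1$. It gives
$$u(x)-|x-a|\le\max\{u(a),-d(a)\}=u(a).$$
In case (ii), apply Lemma \ref{cones} to $-u$ with $a\in\partial\Omega$, $V=\Omega$ and $k=1$. It gives $-u\le d$, so (i) applies.
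\end{proof}

\begin{lem}\label{inradius}
If a supersolution $u\in C(\overline\Omega)$ is positive on a closed ball $\overline{B(a,R)}\subset\Omega$, then $R\le r$.
\end{lem}

\begin{proof}
For $y\in B(a,R)$ put $\rho(y)=R-|y-a|$. Apply Lemma \ref{cones} to $-u$ on $B(y,\rho(y))\setminus\{y\}$, with $k=u(y)/\rho(y)$. This gives
$$u(y)-u(x)\le \frac{u(y)}{\rho(y)}|x-y|\quad\text{for }|x-y|\le\rho(y).$$
Hence $|D\phi(x)|\le u(x)/\rho(x)$ whenever $u-\phi$ has a local minimum at $x\in B(a,R)$. By \eqref{sa} for $-u$, we also have $|D\phi(x)|\ge\Lambda u(x)$, so $\rho(x)\le r$. Points $x$ admitting such a $\phi$ are dense, and we let $x\to a$.
\end{proof}

\begin{lem}\label{reflect}
Let $u\in C(\Omega)$ solve \eqref{eq} outside a locally finite union of hyperplanes. Suppose that, near each point of $\Omega$ on one of these hyperplanes, $u$ is odd under the reflection in that hyperplane. Then $u$ solves \eqref{eq} in $\Omega$.
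\end{lem}

\begin{proof}
Let $\phi$ touch $u$ from above at a point $x$ of a hyperplane with unit normal $e$. Since $u$ vanishes on the hyperplane, \eqref{sa} holds and $D\phi(x)$ is parallel to $e$. Moreover,
$$\phi(x+te)+\phi(x-te)\ge u(x+te)+u(x-te)=0=2\phi(x).$$
Thus $\Delta_\infty\phi(x)\ge0$. The same argument applies to $-u$.
\end{proof}

\section{Proof of Theorem \ref{crit}: ({\bf A}) $\Rightarrow$ ({\bf B})}

Let $(Z^+,Z^-)$ be a saturated $r$-configuration, and define
$$w^\pm(x)=\max\big\{-d(x),\ r-\dist(x,Z^\pm)\big\},\qquad x\in\overline\Omega.$$

\begin{lem}\label{barrier}
The functions $w^\pm$ are subsolutions. They vanish on $\partial\Omega$ and satisfy $|w^\pm|\le r$ and $w^+\le-w^-$. Moreover, $w^\pm=r$ on $Z^\pm$.
\end{lem}

\begin{proof}
Saturation gives $w^\pm\ge-r$. Since $d\ge r$ on $Z^\pm$, we have $r-\dist(x,Z^\pm)\le d(x)$. We also have $\dist(x,Z^+)+\dist(x,Z^-)\ge2r$. These inequalities give every assertion except the subsolution property.

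Let $w$ be one of the two functions, and let $\phi$ touch $w$ from above at $x\in\Omega$. Then $\phi$ touches from above at $x$ a cone $c-|\cdot-a|$, where either $c=0$ and $a\in\partial\Omega$, or $c=r$ and $a$ is a center.

If $x\ne a$, the cone is smooth at $x$ and affine along its gradient. Hence $|D\phi(x)|=1\ge\Lambda|w(x)|$ and $\Delta_\infty\phi(x)\ge0$. If $x=a$, then $w(x)=r$ and $|D\phi(x)|\le1=\Lambda w(x)$. In both cases \eqref{sa} and \eqref{sb} hold.
\end{proof}

\begin{proof}[Proof of {\rm({\bf A})} $\Rightarrow$ {\rm({\bf B})}]
Let $\mathcal S$ be the set of subsolutions $w\in C(\overline\Omega)$ with $w^+\le w\le-w^-$, and put $u=\sup_{w\in\mathcal S}w$. By Lemma \ref{lip}(i), all members of $\mathcal S$ are $1$-Lipschitz. Hence $u$ is a uniform limit of finite maxima of members of $\mathcal S$, and $u\in\mathcal S$.

Suppose that $u$ is not a supersolution. Then some $\phi\in C^2$ touches $u$ from below at a point $x_0\in\Omega$, with $G(\phi,D\phi,D^2\phi)(x_0)<0$. Since $-w^-$ is a supersolution lying above $u$, we must have $u(x_0)<-w^-(x_0)$.

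For small $\delta>0$, the function
$$\phi_\delta=\phi+\delta^5-|\cdot-x_0|^4$$
is a classical subsolution in $B(x_0,\delta)$ and lies below $-w^-$ there. It is less than $u$ near $\partial B(x_0,\delta)$. Replacing $u$ by $\max\{u,\phi_\delta\}$ in this ball gives a member of $\mathcal S$ that exceeds $u$ at $x_0$, which is impossible.

Thus $u$ is a solution. It vanishes on $\partial\Omega$ and equals $\pm r$ on $Z^\pm$.
\end{proof}

\section{Proof of Theorem \ref{crit}: ({\bf B}) $\Rightarrow$ ({\bf C})}

Let $u$ be an eigenfunction with $\|u\|_\infty=r$, and put $Z^\pm=\{u=\pm r\}$. By Lemma \ref{lip}(ii), $u$ is $1$-Lipschitz. Therefore $(Z^+,Z^-)$ is an $r$-configuration, and
$$B(z,r)\subset P:=\{x\in\Omega:u(x)>0\}\quad\text{for every }z\in Z^+.$$
The main step is the continuation of rays across the zero set.

\begin{lem}\label{ray}
Let $z\in Z^+$ and $|\nu|=1$. If $z+r\nu\in\Omega$ and $u(z+r\nu)=0$, then $z+2r\nu\in Z^-$.
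\end{lem}

\begin{proof}
The Lipschitz bound gives $u(z+t\nu)=r-t$ for $0\le t\le r$. Let $T\in[r,2r]$ be the largest number such that $z+t\nu\in\Omega$ and $u(z+t\nu)=r-t$ for all $t\in[0,T]$. It exists because $u=0$ on $\partial\Omega$, while $r-t<0$ for $t>r$.

Suppose that $T<2r$, and put $x=z+T\nu$. Choose $\delta\in(0,r)$ so small that $\overline{B(x,3\delta)}\subset\Omega$ and $u>-r$ on this closed ball. Let $a=x-\delta\nu$. We claim that
\begin{equation}\label{equality}
\min_{\partial B(a,2\delta)}u=u(a)-2\delta.
\end{equation}
Otherwise there is $k\in(0,1)$ such that
$$u\ge u(a)-2k\delta\ \text{ on }\partial B(a,2\delta),\qquad k\ge\Lambda\sup_{B(a,2\delta)}(-u).$$
Lemma \ref{cones}, applied to $-u$ on $B(a,2\delta)\setminus\{a\}$, then gives $u(x)\ge u(a)-k\delta$. But $u(x)=u(a)-\delta$. This proves \eqref{equality}.

Let $x'$ attain the minimum in \eqref{equality}. Then
$$T+\delta=u(z)-u(x')\le|z-x'|\le|z-a|+|a-x'|=T+\delta.$$
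Equality in the triangle inequality forces $x'=z+(T+\delta)\nu$, and $u$ is affine on $[z,x']$. In particular $T+\delta\le 2r$, since $u\ge-r$. This contradicts the choice of $T$.
\end{proof}

\begin{proof}[Proof of {\rm({\bf B})} $\Rightarrow$ {\rm({\bf C})}]
Let $z\in Z^+$ and $|e|=1$. By Lemma \ref{inradius}, for every $t>0$ there is $y_t\notin P$ with $|y_t-z-te|\le r+t^2$. Since $|y_t-z|\ge r$,
$$r^2\le|y_t-z|^2\le(r+t^2)^2+2t\,e\cdot(y_t-z).$$
Let $t\to0$ along a sequence for which $y_t$ converges. The limit is a point $z+r\nu\in\partial P$ with $|\nu|=1$ and $e\cdot\nu\ge0$. Either this point lies on $\partial\Omega$, or Lemma \ref{ray} applies. In both cases $\nu$ is a contact direction at $z$.

The contact directions at $z$ form a compact set, and $e$ was arbitrary. By the separation theorem, their convex hull contains $0$. For $z\in Z^-$, replace $u$ by $-u$.
\end{proof}

\section{Saturated configurations and proof of Theorem \ref{half}}

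We will repeatedly use the following observation.
\begin{equation}\label{tri}
\parbox{0.84\textwidth}{A right triangle whose hypotenuse has length $2r$ and joins $Z^+$ to $Z^-$ lies within distance $2r$ of both $Z^+$ and $Z^-$.}
\end{equation}

\begin{lem}\label{ring}
Let $\Omega$ be a rectangle with sides $A+2r$ and $B+2r$, where $A,B>0$ and
\begin{equation}\label{AB}
\sqrt{A^2+B^2}\le4r\le\frac{A^2+B^2}{\max\{A,B\}}.
\end{equation}
Then $\Omega$ has a saturated $r$-configuration. So does $\Omega\times\prod_{i=3}^n(0,L_i)$, provided that all $L_i\ge2r$.
\end{lem}

\begin{proof}
Center $\Omega$ at the origin, so that $\{d\ge r\}$ is the rectangle $K=[-\frac A2,\frac A2]\times[-\frac B2,\frac B2]$. By \eqref{AB}, there is $t$ with
$$0\le t\le\min\Big\{\frac AB,\frac BA\Big\},\qquad(1+t^2)(A^2+B^2)=16r^2.$$
Let
$$Z^+=\Big\{\pm\frac A2(1,t)\Big\},\qquad Z^-=\Big\{\pm\frac B2(-t,1)\Big\}.$$
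These four points lie one on each side of $K$. They are the vertices of a rhombus of side $2r$, with alternating signs.

The sides and diagonals of the rhombus cut $K$ into eight right triangles, possibly degenerate, and each has a side of the rhombus as its hypotenuse. By \eqref{tri}, the configuration is saturated. For the product domain, use $Z^\pm\times\prod_{i=3}^n[r,L_i-r]$.
\end{proof}

For the unit square we have $A=B=1-2r$, and \eqref{AB} says that $4\le1/r\le2+2\sqrt2$. Theorem \ref{crit} therefore gives
\begin{equation}\label{band}
[4,2+2\sqrt2\,]\subset\sigma_\infty((0,1)^n),\qquad n\ge2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{half}]
(i) Let $u$ be an eigenfunction of the cube with eigenvalue $\Lambda$. Extend it to $\rr^n$ by odd reflection in the hyperplanes $\{x_i\in\mathbb Z\}$. By Lemma \ref{reflect}, the extension solves \eqref{eq} in $\rr^n$.

For each integer $k\ge1$, the function $u(kx)$ is a solution with eigenvalue $k\Lambda$. It vanishes on these hyperplanes and is nonzero in every unit cube of the grid. By \eqref{band}, the spectrum of each domain in (i) contains
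$$\bigcup_{k\ge1}\big[4k,(2+2\sqrt2)k\big].$$
Since $4(k+1)\le(2+2\sqrt2)k$ for $k\ge5$, this union contains $[20,\infty)$.

(ii) Let the box be $\prod_{i=1}^n(0,L_i)$. For $i=1,2$, choose integers $k_i=k_i(r)$ such that $L_i/(k_ir)\to9/2$ as $r\to0$. Put $A=L_1/k_1-2r$ and $B=L_2/k_2-2r$. Then $A/r$ and $B/r$ tend to $5/2$, so \eqref{AB} holds for all small $r$. Hence $1/r$ is an eigenvalue of the cell
$$(0,L_1/k_1)\times(0,L_2/k_2)\times\prod_{i=3}^n(0,L_i).$$
Odd reflection gives an eigenfunction of the box.

(iii) We use complex notation and take $r=1/2$. For small $\delta\in\rr$, set
$$z_0=0,\quad z_1=e^{i\delta},\quad z_\pm=2\cos\Big(\frac\pi8\mp\delta\Big)e^{\pm i\pi/8},\quad z_2=e^{i\delta}+\sqrt2\,e^{-i\delta}.$$
Then $|z_1-z_0|=1$. Since $z_\pm-z_1=e^{i(\pm\pi/4-\delta)}$, the points $z_1,z_+,z_2,z_-$ are the vertices of a unit square.

Put $c=1/(2\sin\frac\pi8)$ and $\varrho=|z_2+c|$, and consider the sector
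$$S=\Big\{-c+\tau e^{i\vartheta}:\ 0<\tau<\varrho+\frac12,\ |\vartheta|<\frac\pi8\Big\}.$$
The points of $S$ at distance at least $1/2$ from $\partial S$ form the set
$$K=\Big\{|\arg z|\le\frac\pi8\Big\}\cap\overline{B(-c,\varrho)}.$$
Let $w_\pm$ be the endpoints of its circular side. At $\delta=0$ one computes $|w_\pm|=2.479\ldots$ and $|z_\pm|=1.847\ldots$, and
$$|w_\pm-z_\pm|<0.64,\qquad|w_\pm-z_2|<0.96.$$
For small $\delta$, therefore, these four distances are less than $1$, and
$$Z^+=\{z_0,z_+,z_-\},\qquad Z^-=\{z_1,z_2\}$$
is an $r$-configuration in $S$.

The set $K$ consists of the isosceles triangles $z_0z_1z_\pm$, the unit square, and two caps. The triangles and the square split into right triangles covered by \eqref{tri}. Each cap is the convex hull of $z_\pm$ and the arc from $z_2$ to $w_\pm$. Along this arc, the distances to $z_\pm$ and to $z_2$ are largest at an endpoint, so they are at most $1$. Thus the configuration is saturated.

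By Theorem \ref{crit} and odd reflection across eight sectors, $2$ is an eigenvalue of a disc of radius $\varrho+1/2$. After scaling, $2\varrho+1$ is an eigenvalue of the unit disc. Finally,
$$\varrho^2=3+c^2+2\sqrt2\cos2\delta+2c(1+\sqrt2)\cos\delta$$
is strictly decreasing in $\delta$ for small $\delta\ge0$. These eigenvalues therefore fill an interval.
\end{proof}

\section{Proof of Theorem \ref{square}}

For $j\ge1$, put $r=1/\mu_j$ and $\tau=(1-2r)/j$. The definition of $\mu_j$ is equivalent to
\begin{equation}\label{tau}
(1-2r)^2+\tau^2=4r^2,\qquad\text{that is,}\qquad\tau^2=4r-1.
\end{equation}
The \emph{$j$-th zigzag} has the centers
\begin{equation}\label{zig}
z_i=\begin{cases}(r+i\tau,\ r),&i\text{ even},\\(r+i\tau,\ 1-r),&i\text{ odd},\end{cases}\qquad 0\le i\le j.
\end{equation}
The even centers form $Z^+$, and the odd centers form $Z^-$.

\begin{lem}\label{zigsat}
The $j$-th zigzag is a saturated $r$-configuration in $Q$. Moreover, if $x\in[r,1-r]^2$ and $\dist(x,Z^\mp)\ge2r$, then $x\in Z^\pm$.
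\end{lem}

\begin{proof}
Centers of opposite signs differ by $1-2r$ vertically and by at least $\tau$ horizontally. By \eqref{tau}, their distance is at least $2r$.

Every $x\in[r,1-r]^2$ differs from some point of $Z^-$ by at most $1-2r$ vertically and at most $\tau$ horizontally. For a nearest point of $Z^-$, equality holds in both bounds only when $x\in Z^+$. The same is true with the signs exchanged.
\end{proof}

\begin{lem}\label{classify}
If $1/4<r<1/2$ and $Q$ has a jammed $r$-configuration, then $1/r=\mu_j$ for some $j\ge1$.
\end{lem}

\begin{proof}
Translate and dilate so that $[r,1-r]^2$ becomes $K=[0,1]^2$. The distance $2r$ becomes
$$s=\frac{2r}{1-2r}>1.$$
Call two centers \emph{neighbors} if they have opposite signs and distance $s$. The contact directions at a center are the directions to its neighbors and the outer normals of the sides of $K$ that contain it.

These normals alone cannot have $0$ in their convex hull, so every center has a neighbor. Since $s>1$, centers of opposite signs never lie on a common closed side.

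\smallskip
\noindent\emph{Step 1. Every center lies on $\partial K$.} Suppose that $z$ is an interior center. Then there are neighbors $z+s\nu_l$ and convex weights $\alpha_l$ with $\sum\alpha_l\nu_l=0$. If $m$ is the midpoint of $K$, then
$$\frac12\ge\sum_l\alpha_l|z+s\nu_l-m|^2=|z-m|^2+s^2>1,$$
a contradiction.

\smallskip
\noindent\emph{Step 2. A center $(x,0)$ with $0<x<1$ has a neighbor with first coordinate at least $x$, and one with first coordinate at most $x$.} A convex combination of contact directions that equals $0$ must give positive weight to some neighbor. The only normal involved is vertical, so the weighted horizontal components of the neighbor directions sum to zero. This proves the assertion. The analogous statement holds on the other open sides.

\smallskip
\noindent\emph{Step 3. Neighbors cannot lie in two adjacent open sides.} Suppose that $z=(x,0)$ and $w=(0,y)$ are neighbors, with $0<x,y<1$. Then $x^2+y^2=s^2>1$, and hence $x+y>1$.

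By Step 2, $z$ has a neighbor $z'$ with $z'_1\ge x$, and $w$ has a neighbor $w'$ with $w'_2\ge y$. Each of $z',w'$ lies on the top side or the right side. They have opposite signs, so they lie on different sides.

If $z'$ is on the top side and $w'$ is on the right side, then
\begin{equation}\label{close}
|z'-w'|^2\le(1-x)^2+(1-y)^2.
\end{equation}
If $z'$ is on the right side and $w'$ is on the top side, then
$$(z'_2)^2=s^2-(1-x)^2>s^2-y^2=x^2.$$
Likewise $w'_1>y$, so \eqref{close} holds again. The right side of \eqref{close} equals $s^2+2-2(x+y)<s^2$. This is impossible for centers of opposite signs.

\smallskip
\noindent\emph{Step 4. Conclusion.} If all centers are corners of $K$, then $s^2=2$. Otherwise we may assume that some center lies in the open bottom side. Put $\kappa=\sqrt{s^2-1}>0$.

By Steps 1 and 3, the neighbors of a center $(x,0)$ with $0<x<1$ lie on the closed top side. By Step 2, both $(x-\kappa,1)$ and $(x+\kappa,1)$ are therefore centers. The same holds with top and bottom exchanged. We may thus move right in steps of $\kappa$ until the first coordinate is exactly $1$, and left until it is exactly $0$. Hence $1/\kappa$ is an integer.

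In both cases $s^2=1+j^{-2}$ for some integer $j\ge1$, and $1/r=2+2/s=\mu_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{square}]
The number $\mu_0=2$ is the first eigenvalue \cite{JLM}. The numbers $\mu_j$, $j\ge1$, are eigenvalues by Lemma \ref{zigsat} and Theorem \ref{crit}. The interval $[4,2+2\sqrt2]$ is given by \eqref{band}.

Conversely, let $\Lambda<4$ be an eigenvalue. By Theorem \ref{crit}, $Q$ has a jammed $r$-configuration with $r=1/\Lambda$. Hence $1/4<r\le1/2$. Either $\Lambda=2$, or Lemma \ref{classify} applies.
\end{proof}

\section{Proofs of Theorem \ref{finite} and Corollary \ref{nonLS}}

In this section $p>2$, so that $W^{1,p}_0(Q)\subset C(\overline Q)$. For $u\ne0$ write
$$R_p(u)=\frac{\|Du\|_p}{\|u\|_p}.$$
The set $\sigma_p(Q)$ consists of the critical values of $R_p$ on $M_p=\{u\in W^{1,p}_0(Q):\|u\|_p=1\}$, where the Palais--Smale condition holds; see \cite{DR,L}. We use the following standard form of the deformation lemma \cite[Chapter II, \S3]{S}.

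\smallskip
\noindent{\bf Deformation lemma.} \emph{If $[\alpha,\beta]\cap\sigma_p(Q)=\emptyset$, there is a homotopy $\eta_s$, $0\le s\le1$, of $\{u\in M_p:R_p(u)\le\beta\}$ into itself such that $\eta_0$ is the identity, $R_p\circ\eta_s\le R_p$, and $R_p\circ\eta_1\le\alpha$.}

\subsection{Limits of eigenfunctions}

The next lemma is the limit argument of \cite{JLM,JL}.

\begin{lem}\label{compact}
Let $p_k\to\infty$, and let $u_k\in W^{1,p_k}_0(Q)$ satisfy $\|u_k\|_\infty=1$ and $\limsup_kR_{p_k}(u_k)\le L$. Then a subsequence converges uniformly to a function $u$ with $\|u\|_\infty=1$, $u=0$ on $\partial Q$ and $\Lip u\le L$.

If, in addition, the $u_k$ are eigenfunctions and $R_{p_k}(u_k)\to\Lambda$, then $\Lambda\in\sigma_\infty(Q)$.
\end{lem}

\begin{proof}
Since $|Q|=1$, for $q\le p_k$ we have $\|Du_k\|_q\le\|Du_k\|_{p_k}\le R_{p_k}(u_k)$. Morrey's inequality and weak lower semicontinuity give the first assertion.

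For the second, note that $\Lambda\ge\Lip u>0$. Let $u-\phi$ have a strict local maximum at $x$. Continuous weak solutions of \eqref{peq} are viscosity solutions \cite{JLM,JL}. Hence, at local maximum points $x_k\to x$ of $u_k-\phi$,
$$|D\phi|^{p_k-2}\Delta\phi+(p_k-2)|D\phi|^{p_k-4}\Delta_\infty\phi+R_{p_k}(u_k)^{p_k}|u_k|^{p_k-2}u_k\ge0.$$
If \eqref{sa} failed, the last term would be negative and would dominate the others for large $k$. If $D\phi(x)\ne0$ and $|D\phi(x)|>\Lambda u(x)$, divide by $(p_k-2)|D\phi(x_k)|^{p_k-4}$. The first term and the positive part of the last term then tend to zero, which gives \eqref{sb}. The same argument applies to $-u$.
\end{proof}

\subsection{A local linking at each zigzag}

Fix $j\ge1$ and write $\mu=\mu_j=1/r$. Let $\tau$ and $z_i$ be as in \eqref{tau} and \eqref{zig}, and put $U_i=\overline{B(z_i,\tau/4)}$. For nonzero $u\in C(\overline Q)$, define
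$$\Psi(u)=(\Psi_0(u),\dots,\Psi_j(u)),\qquad\Psi_i(u)=\frac{\max_{U_i}(-1)^iu}{\|u\|_\infty}\le1.$$
The map $\Psi$ is continuous and invariant under multiplication by positive constants. Write $\one=(1,\dots,1)$.

\begin{lem}\label{rigid}
Suppose that $u=0$ on $\partial Q$, $\|u\|_\infty=1$, $\Lip u\le\mu$ and $\Psi(u)=\one$. Then $\Lip u=\mu$ and $\{u=\pm1\}=Z^\pm$.
\end{lem}

\begin{proof}
Let $\rho=1/\Lip u\ge r$, and choose $y_i\in U_i$ with $u(y_i)=(-1)^i$. Then $y_i\in[\rho,1-\rho]^2$ and $|y_{i+1}-y_i|\ge2\rho$. By the choice of $U_i$, the first coordinates of the $y_i$ increase with $i$. Each increment is at least
$$\sqrt{4\rho^2-(1-2\rho)^2}=\sqrt{4\rho-1}\ge\tau,$$
while their sum is at most $1-2\rho\le j\tau$. Equality must hold throughout, so $\rho=r$ and $y_i=z_i$.

A point where $u=\pm1$ lies in $[r,1-r]^2$, at distance at least $2r$ from $Z^\mp$. By Lemma \ref{zigsat}, it belongs to $Z^\pm$.
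\end{proof}

\begin{lem}\label{isolate}
\begin{enumerate}
\item[(i)] Given $\epsilon>0$, for all large $p$ every $u\in M_p$ with $\Psi(u)=\one$ satisfies $R_p(u)>\mu-\epsilon$.
\item[(ii)] There is $\theta>0$ such that, for all large $p$ and all $u\in M_p$,
$$R_p(u)\le\mu+\theta\ \text{ and }\ \min_i\Psi_i(u)\ge1-\theta\quad\Longrightarrow\quad\max_i\Psi_i(u)=1.$$
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) follows by contradiction from Lemmas \ref{compact} and \ref{rigid}.

If (ii) fails, there are $p_k\to\infty$ and $u_k$, rescaled so that $\|u_k\|_\infty=1$, with
$$R_{p_k}(u_k)\le\mu+\frac1k,\qquad1-\frac1k\le\Psi_i(u_k)<1\quad\text{for all }i.$$
By Lemmas \ref{compact} and \ref{rigid}, a subsequence converges uniformly to a function $u$ with $\{u=\pm1\}=Z^\pm$. Choose $x_k$ with $|u_k(x_k)|=1$. Along a further subsequence, $x_k\to z_i$ for some $i$ and $u_k(x_k)=(-1)^i$. Hence $\Psi_i(u_k)=1$ for large $k$, a contradiction.
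\end{proof}

Assertion (ii) remains true when $\theta$ is decreased. Set
$$D=\big\{a\in[1-\theta,1]^{j+1}:\max_ia_i=1\big\},\qquad\partial D=\big\{a\in D:\min_ia_i=1-\theta\big\}.$$
The map $a\mapsto(a_1-a_0,\dots,a_j-a_0)$ is a homeomorphism of $D$ onto a convex body in $\rr^j$. It takes $\partial D$ onto the boundary of that body and $\one$ to an interior point.

\begin{lem}\label{family}
If $\theta$ is small, there is a map $\gamma$ on $D$, continuous into $W_0^{1,p}(Q)$ for every finite $p$, such that
$$\|\gamma(a)\|_\infty=1,\qquad\Psi(\gamma(a))=a,\qquad\Lip\gamma(a)\le\mu,$$
and $\sup_{a\in\partial D}\Lip\gamma(a)<\mu$.
\end{lem}

\begin{proof}
Put $\tau_i=\sqrt{2\rho(a_i+a_{i+1})-1}$, and consider the equation
$$\rho a_0+\sum_{i=0}^{j-1}\tau_i+\rho a_j=1.$$
By \eqref{tau}, it holds at $a=\one$, $\rho=r$, where $\tau_i=\tau>0$. Its left side has positive derivatives in $\rho$ and in each $a_i$. For $a$ near $\one$ it therefore defines a smooth function $\rho(a)$, strictly decreasing in each variable. In particular, $\rho(a)>r$ on $D\setminus\{\one\}$.

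Let $y_i$ have first coordinate $\rho a_0+\sum_{l<i}\tau_l$. Let its second coordinate be $\rho a_i$ for even $i$, and $1-\rho a_i$ for odd $i$. Then $y_i\to z_i$ as $a\to\one$, and
$$|y_{i+1}-y_i|^2=\tau_i^2+\big(1-\rho(a_i+a_{i+1})\big)^2=\rho^2(a_i+a_{i+1})^2.$$
So consecutive discs $B(y_i,\rho a_i)$ are tangent. The first touches the left side of $Q$, the last touches the right side, and each touches the bottom or the top. At $a=\one$, all other inequalities expressing containment in $Q$ or disjointness of discs of opposite parity are strict. For small $\theta$, therefore, all the discs lie in $Q$, and discs of opposite parity are disjoint.

Define
$$\gamma(a)(x)=\max_{i\text{ even}}\Big(a_i-\frac{|x-y_i|}{\rho}\Big)_+-\max_{i\text{ odd}}\Big(a_i-\frac{|x-y_i|}{\rho}\Big)_+.$$
This function vanishes on $\partial Q$, has supremum norm $1$, and has Lipschitz constant $1/\rho(a)$. It depends continuously on $a$ in $W^{1,p}$, because translations, dilations and lattice operations are continuous in that space.

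For small $\theta$ we have $y_i\in U_i$, and every other cone of the same parity is less than $1-\theta$ on $U_i$. Hence $\Psi_i(\gamma(a))=a_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
By Lemma \ref{compact} and Theorem \ref{square}, every limit point of $\sigma_p(Q)\cap(0,b]$ as $p\to\infty$ is one of the numbers $\mu_j<b$. It remains to show that $\dist(\mu_j,\sigma_p(Q))\to0$ for each $j$. For $j=0$ this is proved in \cite{JLM}, so let $j\ge1$.

Fix $\theta$ as in Lemmas \ref{isolate} and \ref{family}. Take any $\epsilon\in(0,\theta)$ with $\sup_{\partial D}\Lip\gamma<\mu-\epsilon$. The functions $\gamma(a)$ are uniformly Lipschitz, so $\|\gamma(a)\|_p\to1$ uniformly on $D$. For large $p$, the normalized family $\gamma_p=\gamma/\|\gamma\|_p$ therefore satisfies
\begin{equation}\label{levels}
R_p\circ\gamma_p\le\mu+\epsilon\ \text{ on }D,\qquad R_p\circ\gamma_p\le\mu-\epsilon\ \text{ on }\partial D.
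\end{equation}
We also take $p$ large enough for both parts of Lemma \ref{isolate}.

Let $\Sigma=D/\partial D$, a $j$-sphere with base point $[\partial D]$. On $\{u\in M_p:R_p(u)\le\mu+\epsilon\}$ define
$$\widehat\Psi(u)=\begin{cases}[\Psi(u)],&\min_i\Psi_i(u)\ge1-\theta,\\ [\partial D],&\min_i\Psi_i(u)\le1-\theta.\end{cases}$$
By Lemma \ref{isolate}(ii), this is a well-defined continuous map into $\Sigma$. By Lemma \ref{isolate}(i), it omits the point $[\one]$ on $\{R_p\le\mu-\epsilon\}$.

Suppose that $[\mu-\epsilon,\mu+\epsilon]\cap\sigma_p(Q)=\emptyset$, and let $\eta_s$ be given by the deformation lemma. By \eqref{levels},
$$f_s=\widehat\Psi\circ\eta_s\circ\gamma_p:(D,\partial D)\longrightarrow\big(\Sigma,\Sigma\setminus\{[\one]\}\big)$$
is a homotopy of maps of pairs. The map $f_0$ is the quotient map, so it induces an isomorphism of the relative homology groups $H_j\cong\mathbb Z$. The image of $f_1$ lies in $\Sigma\setminus\{[\one]\}$, so $f_1$ induces the zero map. This contradiction shows that $\dist(\mu_j,\sigma_p(Q))\le\epsilon$ for all large $p$.
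\end{proof}

\begin{proof}[Proof of Corollary \ref{nonLS}]
Divide $\overline Q$ into four closed squares $K_1,\dots,K_4$ of side $1/2$. The map
$$\Gamma(u)=\Big(\max_{K_l}u+\min_{K_l}u\Big)_{l=1}^4\in\rr^4$$
is odd and continuous. We claim that, for large $p$, it has no zero on $\{u\in M_p:R_p(u)\le4\}$.

Otherwise Lemma \ref{compact} gives a function $u$ that vanishes on $\partial Q$ and satisfies $\|u\|_\infty=1$, $\Lip u\le4$ and $\Gamma(u)=0$. On a square $K_l$ where $|u|$ reaches $1$, the function takes both values $1$ and $-1$. The two points where it does so are at distance at least $1/2$. They also lie in $K_l\cap[\frac14,\frac34]^2$, which has diameter $\sqrt2/4<1/2$. This proves the claim.

The set $\{u\in M_p:R_p(u)\le4\}$ thus has genus at most $4$, and $\lambda_5(p)\ge4^p$ for large $p$.

Now choose $b$ with $\mu_{N+3}<b<\mu_{N+4}$. By Theorem \ref{finite}, for large $p$ the set $\sigma_p(Q)\cap(0,b]$ is contained in $N+4$ small closed intervals about $\mu_0,\dots,\mu_{N+3}$, which are pairwise disjoint, and it meets each of them. Select one point of $\sigma_p(Q)\cap(0,b]$ in each interval. The $p$-th powers of these points are eigenvalues smaller than $\lambda_5(p)$, separated by intervals free of eigenvalues. At most four of them belong to $\{\lambda_k(p)\}_{k\ge1}$.
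\end{proof}

\begin{thebibliography}{99}

\bibitem{BBK} Y. Baryshnikov, P. Bubenik and M. Kahle, Min-type Morse theory for configuration spaces of hard spheres, Int. Math. Res. Not. (2014), 2577--2592.

\bibitem{BR} P. A. Binding and B. P. Rynne, Variational and non-variational eigenvalues of the $p$-Laplacian, J. Differential Equations 244 (2008), 24--39.

\bibitem{B} V. Bobkov, Non-Ljusternik--Schnirelman eigenvalues of the pure $p$-Laplacian exist, preprint, 2026.

\bibitem{BBT} F. Bozorgnia, L. Bungert and D. Tenbrinck, The infinity Laplacian eigenvalue problem: reformulation and a numerical scheme, arXiv:2004.08127.

\bibitem{BF} L. Brasco and G. Franzina, A pathological example in nonlinear spectral theory, Adv. Nonlinear Anal. 8 (2019), 707--714.

\bibitem{CD} T. Champion and L. De Pascale, Asymptotic behaviour of nonlinear eigenvalue problems involving $p$-Laplacian-type operators, Proc. Roy. Soc. Edinburgh Sect. A 137 (2007), 1179--1195.

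\bibitem{CE} M. G. Crandall and L. C. Evans, A remark on infinity harmonic functions, Electron. J. Differ. Equ. Conf. 6 (2001), 123--129.

\bibitem{CEG} M. G. Crandall, L. C. Evans and R. F. Gariepy, Optimal Lipschitz extensions and the infinity Laplacian, Calc. Var. Partial Differential Equations 13 (2001), 123--139.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem{DR} P. Dr\'abek and S. B. Robinson, Resonance problems for the $p$-Laplacian, J. Funct. Anal. 169 (1999), 189--200.

\bibitem{FWZ} P. Fa, C. Wang and Y. Zhou, Regularity of absolute minimizers for continuous convex Hamiltonians, arXiv:1901.02379.

\bibitem{HSY} R. Hynd, C. K. Smart and Y. Yu, Nonuniqueness of infinity ground states, Calc. Var. Partial Differential Equations 48 (2013), 545--554.

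\bibitem{JL} P. Juutinen and P. Lindqvist, On the higher eigenvalues for the $\infty$-eigenvalue problem, Calc. Var. Partial Differential Equations 23 (2005), 169--192.

\bibitem{JLM} P. Juutinen, P. Lindqvist and J. J. Manfredi, The $\infty$-eigenvalue problem, Arch. Ration. Mech. Anal. 148 (1999), 89--105.

\bibitem{L} P. Lindqvist, A nonlinear eigenvalue problem, in: Topics in Mathematical Analysis, World Scientific, 2008, 175--203.

\bibitem{LM} Q. Liu and A. Mitsuishi, Principal eigenvalue problem for infinity Laplacian in metric spaces, Adv. Nonlinear Stud. 22 (2022); arXiv:2109.08897.

\bibitem{P} K. Perera, Nontrivial critical groups in $p$-Laplacian problems via the Yang index, Topol. Methods Nonlinear Anal. 21 (2003), 301--309.

\bibitem{S} M. Struwe, Variational Methods, 4th ed., Springer, 2008.

\bibitem{Y} Y. Yu, Some properties of the ground states of the infinity Laplacian, Indiana Univ. Math. J. 56 (2007), 947--964.

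\bibitem{Z} D. Zhang, Homological eigenvalues of graph $p$-Laplacians, preprint, 2021.

\end{thebibliography}

\end{document}
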